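\documentclass{amsart}
\usepackage{amssymb,amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\f}{\varphi}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title{A Noether inequality for $K$-trivial contractions of 3-folds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Y$ be a Gorenstein canonical 3-fold singularity with $r\geq 1$ crepant divisors over the singular point. We prove that a minimal model of $Y$ has Picard number at most $3r+6$. In particular, the class group of $Y$ has rank at most $2r+6$. The bound is attained for every $r$, and we give an analytic normal form for the singularities that attain it. No assumption is made on the singular locus of $Y$ or on the configuration of the exceptional surfaces.
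\end{abstract}

\maketitle

\section{Introduction}

A birational contraction is \emph{$K$-trivial} if the canonical class vanishes on the curves it contracts. All birational contractions of Calabi--Yau 3-folds are of this kind. Applied to a smooth 3-fold, such a contraction produces Gorenstein canonical singularities. The case of a single surface contracted to a point is well understood. The surface is a del Pezzo surface (\cite{R1}, \cite{Wi}, \cite{Gr}), and Tam\'as \cite{Ta} showed that it determines the contraction analytically when it is normal of degree at least $5$. The list of possibilities is short because of Noether's formula $K^2+\rho=10$.

In this paper we find what replaces this formula when any number of surfaces is contracted. Let $(Y,q)$ be the analytic germ of a Gorenstein canonical 3-fold singularity, not necessarily isolated. Set
\begin{align*}
r&=\#\{\text{crepant divisors with center } q\},\\
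f&=\rank\Cl(\OO_{Y,q})+\#\{\text{crepant divisors whose center is a curve}\}.
\end{align*}
A minimal model of $Y$, for instance a projective crepant resolution, has relative Picard number $r+f$. Our main result is the following.

\begin{theorem}[Main Theorem]\label{T:main}
Suppose that $r\geq1$.
\begin{enumerate}
\item We have $f\leq 2r+6$.
\item If $f=2r+6$, then $(Y,q)$ is isomorphic to a hypersurface
\[
x^2=y^3+A(z,w)\,y^2+B(z,w)\,y+C(z,w),
\]
where the power series $A,B,C$ have orders at least $2$, $r+3$, $2r+4$.
\item Conversely, for each $r\geq1$, general forms $A,B,C$ of degrees $2$, $r+3$, $2r+4$ define an isolated canonical singularity with $r$ crepant divisors and $f=2r+6$.
\end{enumerate}
\end{theorem}

\begin{corollary}
Let $X\to Y$ be a $K$-trivial birational contraction of a smooth projective 3-fold. If a fiber contains exactly $r\geq1$ surfaces, then its second Betti number is at most $3r+6$.
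\end{corollary}

Part (1) follows from a finer inequality. Order the crepant divisors with center $q$ by declaring $E\leq E'$ if $\ord_E g\leq\ord_{E'}g$ for all $g\in\OO_{Y,q}$. For such a divisor $S$ put
\[
I_n=\{g:\ord_Sg\geq n\},\qquad \vol(S)=\lim_{n\to\infty} \frac{6\dim\OO_{Y,q}/I_n}{n^3}.
\]

\begin{theorem}\label{T:vol}
If $S$ is maximal for this order, then $\vol(S)>0$ and
\[
f+\vol(S)\leq 2r+7.
\]
\end{theorem}

For the cone over a smooth del Pezzo surface of degree $d$ we have $r=1$, $f=9-d$ and $\vol(S)=d$. Equality holds in this case, and it is Noether's formula.

We know of no earlier bound for $f$ that holds for all $r$ and all $Y$. If $Y$ is the toric singularity of a lattice polygon with $i$ interior and $b$ boundary lattice points, then $r=i$ and $f=b-3$. Scott's inequality $b\leq 2i+7$ (\cite{Sc}; see also \cite{HS}) then gives $f\leq 2r+4$.

In physics, $r$ and $f$ are the rank and the geometric flavor rank of the five-dimensional superconformal field theory attached to $Y$ \cite{XY}. Lists for $r=2,3$ have been compiled by physical arguments, or under hypotheses on the exceptional surfaces (\cite{JKKV}, \cite{Bh}), and Wang \cite{Wa} has recently found equations for the geometric entries. The largest flavor algebra he records for $r=3$ is $\mathfrak{so}(24)$, with $f=12$. The value $2r+6$ is that of a known series of theories, with gauge group $Sp(r)$ and $2r+5$ flavors (see \cite{ALLSW}). The Main Theorem shows that no Gorenstein canonical singularity exceeds this series.

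Here is an outline of the proof. We contract all the crepant divisors over $q$ except $S$. Models of this kind are also used in \cite{Wa}. The maximality of $S$ forces the contracted divisors to have coefficients less than $1$ in the pull-back of $S$. We deduce vanishing theorems for the strict transform $M$ of $S$ on a minimal model (\S\ref{S:prelim}), and show that the curves on $M$ span a space of dimension at most $10-M^3$ (\S\ref{S:curves}).

The difference $\vol(S)-M^3$ is a sum of terms coming from the contracted divisors. These terms depend only on the local class of $M$. So, although $M$ may be badly singular, we can compute them on a general local member of its linear system, which is smooth (\S\ref{S:red}). It remains to show that a large local term forces many crepant divisors. We produce them in \S\ref{S:count} and make the comparison in \S\ref{S:local}. Parts (2) and (3) are proved in \S\ref{S:eq} and \S\ref{S:ex}.

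\begin{remark}
The hypothesis $r\geq1$ is necessary: the singularity $xy=z^k+w^k$ has $r=0$ and $f=k-1$.
\end{remark}

\noindent{\bf Conventions/Notations.}
\begin{enumerate}
\item We work with complex analytic spaces that are projective over the germ $(Y,q)$, and we shrink $Y$ as needed. The space $N_1(X/Y)$ is spanned by the curves over $q$.
\item The product of three $\Q$-Cartier divisors is defined whenever one of them is compact.
\item For the minimal model program (MMP) and the vanishing theorems in this setting we refer to \cite{Ka} and \cite{Fu}. Our terminology is that of \cite{KM}.
\end{enumerate}

\section{Preliminaries}\label{S:prelim}

\subsection{Crepant models}
A \emph{crepant model} is a projective bimeromorphic morphism $Z\to Y$ with $Z$ normal and $K_Z$ the pull-back of $K_Y$. Then $K_Z\sim0$, and $Z$ has rational Gorenstein singularities. On a $\Q$-factorial crepant model we can run the MMP for any divisor.

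A \emph{minimal model} is a $\Q$-factorial terminal crepant model $X$. Its exceptional divisors are exactly the crepant divisors of $Y$. Its singularities are isolated hypersurface singularities, and every Weil divisor on it is Cartier \cite[Lemma 5.1]{Ka}. We have $\rho(X/Y)=r+f$. By the exponential sequence, this is also the second Betti number of the fiber over $q$.

We shall use the following fact twice.

\begin{lemma}[{\cite[Lemma 3.4.4]{VdB}}]\label{L:gen}
Let $g\colon T\to T'$ be a projective morphism with fibers of dimension at most $1$ and $Rg_*\OO_T=\OO_{T'}$. Then every $g$-nef line bundle is $g$-generated.
\end{lemma}

\subsection{The model attached to a maximal divisor}
From now on $r\geq1$, and $S$ is a maximal crepant divisor with center $q$. Let $E_1,\dots,E_{r-1}$ be the others.

Start from a minimal model and run the MMP for $\sum E_j$, which contracts exactly these divisors. Then run the MMP for $-S$. This consists of flops: it cannot contract $S$, and on the other exceptional divisors the general contracted curve misses $S$. We obtain a $\Q$-factorial crepant model $\psi\colon Z\to Y$ on which $-S$ is nef, hence semiample. By the negativity lemma \cite[3.39]{KM}, $\psi^{-1}(q)=S$, and $S$ is not contracted on the ample model of $-S$. Thus
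\[
\rho(Z/Y)=f+1,\qquad \vol(S)=S^3>0 .
\]

Let $\f\colon X\to Z$ be a minimal model of $Y$ lying over $Z$, and put $\pi=\psi\f$. Let $M\subset X$ be the strict transform of $S$. After flops over $Z$ we may assume that $M$ is $\f$-nef. Write
\[
D=\f^*S=M+N,\qquad N=\sum c_jE_j .
\]
Since $Z$ is $\Q$-factorial, the exceptional locus of $\f$ is $\bigcup E_j$.

\begin{lemma}\label{L:coeff}
\begin{enumerate}
\item We have $0<c_j<1$ for all $j$.
\item Let the curve $B\subset Z$ be the center of some $E_j$. Then $Z$ has transversal type $A_{e-1}$ at a general point of $B$, for some $e=e_B\geq2$. There are exactly $e-1$ crepant divisors $E_{B,1},\dots,E_{B,e-1}$ with center $B$, and $E_{B,i}$ has coefficient $1-i/e$ in $N$. The general fiber $\gamma_i$ of $E_{B,i}\to B$ is irreducible, with $M\cdot\gamma_1=1$ and $M\cdot\gamma_i=0$ for $i\geq2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $c_j>0$ because $\f(E_j)\subset S$. By maximality there is a function $g$ with $\ord_{E_j}g<\ord_Sg$. The divisor of $g$ on $Z$ is at least $(\ord_Sg)S$, so $\ord_{E_j}g\geq c_j\ord_Sg$.

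(2) Restrict to a general transversal slice, which is a Du Val singularity. On its minimal resolution, $-N$ has the same degree as $M$ on each exceptional curve, and this degree is a nonnegative integer. So $N$ is a nonzero sum of fundamental weights of the root system.

The coefficient of a fundamental weight at its own vertex is at least $1$, except at the two ends of a diagram of type $A$. A sum of two end weights also has a coefficient at least $1$. By (1), $N$ is therefore a single end weight. Its coefficients $1-i/e$ are distinct, so the $e-1$ curves lie on distinct divisors.
\end{proof}

In particular, $S$ has Cartier index $e_B$ at a general point of $B$. If $r_p$ denotes the number of crepant divisors whose center is the point $p\in Z$, then
\begin{equation}\label{E:r}
r-1=\sum_B(e_B-1)+\sum_pr_p .
\end{equation}

\subsection{Vanishing}

\begin{proposition}\label{P:van}
\begin{enumerate}
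\item Let $\pi_1\colon X_1\to Y$ be any minimal model, and let $M_1$ be the transform of $S$. Then $H^1(\OO_{M_1})=H^2(\OO_{M_1})=0$.
\item We have $R^i\f_*\OO_X(-M)=0$ for $i>0$.
\item The line bundle $\OO_X(M)$ is $\f$-generated.
\end{enumerate}
\end{proposition}

\begin{proof}
Since $-D$ is semiample, there is an effective $H\sim_\Q-D$ with small coefficients and no exceptional components. Then $\Delta=N+H\sim_\Q-M$ and $\lfloor\Delta\rfloor=0$. The same holds for the transform of $\Delta$ on $X_1$. Its multiplier ideal $\mathcal J$ therefore defines a subspace of dimension at most $1$.

Nadel vanishing gives $R^2\pi_{1*}\mathcal J(-M_1)=0$, and hence $R^2\pi_{1*}\OO(-M_1)=0$. Since $R^i\pi_{1*}\OO_{X_1}=0$ for $i>0$, this proves (1). The same argument over $Z$ gives $R^2\f_*\OO_X(-M)=0$.

The sheaf $R^1\f_*\OO_X(-M)$ is the cokernel of $\OO_Z\to\f_*\OO_M$. It has finite support by Lemma \ref{L:coeff}(2). The Leray spectral sequence gives an exact sequence
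\[
R^1\pi_*\OO_X(-M)\longrightarrow\psi_*R^1\f_*\OO_X(-M)\longrightarrow R^2\psi_*\OO_Z(-S).
\]
The first term vanishes because $H^0(\OO_M)=\C$. The last vanishes by the Kawamata--Viehweg theorem. This proves (2).

By (2) and Lemma \ref{L:gen}, $\OO_M(M)$ is generated over $S$. Its sections lift to $X$ because $R^1\f_*\OO_X=0$. This proves (3).
\end{proof}

\section{Curves on the divisor $M$}\label{S:curves}

In this section $X$ is any minimal model and $M$ is the transform of $S$. Let $\rho_X(M)$ be the dimension of the subspace of $N_1(X/Y)$ spanned by the curves on $M$. Note that $\omega_M=\OO_M(M)$, so $M^3=K_M^2$.

\begin{proposition}\label{P:noether}
We have $\rho_X(M)\leq10-M^3$. If equality holds, then $M$ is a smooth rational surface.
\end{proposition}

\begin{proof}
We use an observation of Mori \cite[\S2]{Mo}. Let $\Sigma\subset X$ be a smooth rational curve with ideal $\mathcal I$. The natural map $\bigwedge^2(\mathcal I/\mathcal I^2)\otimes\Omega^1_\Sigma\to\omega_X|_\Sigma\simeq\OO_\Sigma$ is generically an isomorphism. Hence
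\begin{equation}\label{E:mori}
\text{a locally free quotient of $\mathcal I/\mathcal I^2$ of rank $2$ has degree at most $2$.}
\end{equation}

The MMP for $M$ over $Y$ consists of finitely many flops followed by the contraction of $M$. We argue by induction on the number of flops. Let $g\colon X\to\bar X$ be the first extremal contraction.

\smallskip
\noindent{\bf Case 1: $g$ contracts $M$ to a point.} (For smooth $X$, compare \cite[Theorem 5.2]{Gr}.) Here $\rho_X(M)=1$, and $M$ is a Gorenstein del Pezzo surface of degree $d=M^3$. We may assume $d\geq5$. Then $M$ is not a cone over a curve of arithmetic genus $1$, since the vertex would have embedding dimension $d>4$. If $M$ is normal, it follows from \cite{HW} that $d\leq9$, with equality only for $\PP^2$.

Suppose $M$ is not normal, and let $\nu\colon\tilde M\to M$ be the normalization. By \cite[\S1]{R3}, $L=-\nu^*K_M$ embeds $\tilde M$ as a smooth rational scroll of degree $d$. The conductor is a conic $\Theta\sim-K_{\tilde M}-L$. It maps with degree $2$ onto a line $\Sigma$, whose ideal in $M$ is $\nu_*\OO(-\Theta)$.

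We compute $\Theta^2=4-d$. So $\nu_*\OO_\Theta(-\Theta)$ is a rank $2$ quotient of the conormal sheaf of $\Sigma$, with Euler characteristic $d-3$ and degree $d-5$. By \eqref{E:mori}, $d\leq7$.

\smallskip
\noindent{\bf Case 2: $g$ contracts $M$ to a curve.} Here $\rho_X(M)=2$. Since $H^1(\OO_M)=0$, the Stein factorization is a flat map $M\to\PP^1$. Each fiber $F$ has $H^1(\OO_F)=0$, because $R^1g_*\OO_X=0$. So the ample bundle $\omega_F^{-1}$ has degree $2$ and is generated by its three sections. It is normally generated by Castelnuovo--Mumford regularity. Thus $F$ is a plane conic.

Let $\mathcal V$ be the direct image of $\omega_M^{-1}$ on $\PP^1$, and let $v$ be its degree. By adjunction, $M\subset\PP(\mathcal V)$ is defined by a section of $S^2\mathcal V\otimes\OO(2-v)$, and $M^3=v+2$. If the general conic is smooth, the discriminant has degree $6-v\geq0$. Then $M^3\leq8$, with equality only for a $\PP^1$-bundle.

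Otherwise the general conic is a pair of distinct lines. The equation then lies in $S^2\mathcal V'\otimes\OO(2-v)$ for a subbundle $\mathcal V'$ of rank $2$. Put $u=\deg\mathcal V/\mathcal V'$. The discriminant of this binary form has degree $4-2u$, which is positive because $M$ is irreducible. So $u\leq1$. The surface $M$ is double along the section $\PP(\mathcal V/\mathcal V')$. The conormal sheaf of this section in $M$ is therefore $\mathcal V'\otimes\OO(-u)$. By \eqref{E:mori}, $v-3u\leq2$. Hence $M^3\leq7$.

\smallskip
\noindent{\bf Case 3: $g$ is small.} Let $X^+$ be the flop and $M^+$ the transform of $M$. Identify $N_1(X/Y)$ with $N_1(X^+/Y)$. The class of a curve and that of its strict transform differ by a multiple of the flopped ray. So
\[
\rho_X(M)\leq\rho_{X^+}(M^+)+1,
\]
with equality only if no flopped curve lies on $M^+$.

Let $a$ and $b$ be the pull-backs of $M$ and $M^+$ to the normalized graph of the flop. By the negativity lemma, $G=a-b$ is effective and nonzero. Each component of $G$ is finite over the product of a flopping curve and a flopped curve. Therefore $Ga^2=Gb^2=0$, and
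\[
(M^+)^3-M^3=G\cdot(-a)\cdot b\geq1.
\]
The inequality follows by induction.

Suppose equality holds. Then $M^+$ is smooth and rational, contains no flopped curve, and has $K_{M^+}^2=K_M^2+1$. Put $\bar M=g(M)$. Since $-M$ is $g$-ample, $Rg_*\OO_M=\OO_{\bar M}$. So $\chi(\OO_{\bar M})=1=\chi(\OO_{M^+})$. The finite map $M^+\to\bar M$ is an isomorphism outside a finite set, so it is an isomorphism.

We can now write $g_*\omega_M^{-1}=\mathfrak a\,\omega_{\bar M}^{-1}$ for an ideal $\mathfrak a$ of finite colength. By Lemma \ref{L:gen}, $M$ is finite and birational over the blow-up of $\mathfrak a$. The multiplicity of $\mathfrak a$ is $K_{\bar M}^2-K_M^2=1$. Hence $\mathfrak a$ is the ideal of a point, and $M$ is its blow-up.
\end{proof}

\section{Counting crepant divisors}\label{S:count}

\subsection{Weights on hyperquotients}
Let $V=\{F=0\}\subset\C^4$ be a canonical hypersurface germ that is not a coordinate hyperplane. Let $\mu_m$ act diagonally on $\C^4$, freely in codimension $1$, preserving $V$ and a generator of $\omega_V$. Then $V/\mu_m$ is Gorenstein canonical.

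A \emph{weight of type $\zeta\in\mu_m$} is a vector $\nu\in\Q_{>0}^4$ such that $\zeta$ multiplies the coordinate $x_j$ by $\exp(2\pi i\nu_j)$. Let $\nu(F)$ be the weighted order of $F$, and let $F_\nu$ be its initial form. Put
\[
\mathcal A(\nu)=\nu_1+\nu_2+\nu_3+\nu_4-\nu(F).
\]
This is an integer, since the Poincar\'e residue is invariant.

\begin{lemma}\label{L:weights}
\begin{enumerate}
\item Every weight has $\mathcal A(\nu)\geq1$.
\item The weights for which $\mathcal A(\nu)=1$ and $F_\nu$ is not a monomial give distinct crepant divisors over the origin of $V/\mu_m$.
\item If some weight of type $\zeta$ has $\mathcal A(\nu)=1$, then some weight of type $\zeta$ is as in (2).
\end{enumerate}
\end{lemma}

\begin{proof}
The pair $(\C^4,V)$ is plt by inversion of adjunction, and $\mathcal A$ computes its log discrepancies on monomial valuations. So $\mathcal A$, which is a rational piecewise linear function on $\mathbb R^4_{\geq0}$, is positive away from $0$. This proves (1) and shows that the set $\{\mathcal A=1\}$ is bounded.

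If $\mathcal A(\nu)=1$, then $\nu$ is primitive, and its toric blow-up is crepant for the pair $(\C^4/\mu_m,V/\mu_m)$. If $F_\nu$ is not a monomial, the strict transform of $V/\mu_m$ meets the open orbit of the exceptional divisor. By adjunction, a divisor of its normalization lying over this intersection has discrepancy at most $0$. It is therefore crepant. The orders of the coordinates along it are proportional to $\nu$, so they determine $\nu$. This proves (2).

Suppose that $\mathcal A(\nu)=1$ and that $F_\nu$ is a monomial involving $x_j$. All other monomials of $F$ have weight at least $\nu(F)+1$. Increase $\nu_j$ by $1$. Then $\nu(F)$ increases by at least $1$, so $\mathcal A$ remains $1$, and the type is unchanged. By boundedness this process stops, which proves (3).
\end{proof}

\subsection{A lower bound in terms of the index}
The idea of comparing $\zeta$ with $\zeta^{-1}$ in the next proof comes from the classification of terminal singularities \cite{R2}.

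\begin{proposition}\label{P:index}
Let $m$ be the Cartier index of $S$ at a point $p\in Z$. Let $b$ run over the branches at $p$ of the curves $B$, and put $e_b=e_B$. Then
\[
2r_p\geq m-1-\sum_b(e_b-1).
\]
\end{proposition}

\begin{proof}
Let $(\tilde Z,\tilde p)\to(Z,p)$ be the cyclic cover of degree $m$ defined by $S$. It is Gorenstein canonical, and $\mu_m$ preserves a generator of $\omega_{\tilde Z}$. Let $g\colon V\to\tilde Z$ be an equivariant terminal crepant model.

First we find a fixed point. Let $\mathfrak m$ be the ideal of $\tilde p$, and let $c$ be its log canonical threshold. Let $W\subset V$ be defined by the multiplier ideal $\mathcal J(V,\mathfrak m^c)$. By local vanishing \cite[9.4.17]{La},
\[
Rg_*\mathcal J(V,\mathfrak m^c)=\mathcal J(\tilde Z,\mathfrak m^c)=\mathfrak m.
\]
So $W$ is an invariant projective scheme with $R\Gamma(\OO_W)=\C$. By the Lefschetz formula for coherent cohomology \cite{BFQ}, a generator of $\mu_m$ fixes a point $o\in W$. We divide the elements $\zeta\neq1$ into three classes.

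(a) The element $\zeta$ fixes pointwise a curve of $V$ through $o$ that is not contracted to $\tilde p$. This curve lies over a branch $b$, and $\zeta\in\mu_{e_b}$. There are at most $\sum(e_b-1)$ such elements.

(b) The element $\zeta$ fixes pointwise a curve through $o$ that is contracted to $\tilde p$. If the inertia group of this curve is $\mu_e$, then $V/\mu_m$ has transversal type $A_{e-1}$ along its image. There is no monodromy, because for $e\geq3$ the two normal directions have different characters. So the curve gives $e-1$ crepant divisors with center $p$. In all, we obtain at least as many divisors as there are elements in this class.

(c) The point $o$ is an isolated fixed point of $\zeta$. Suppose $V$ is smooth at $o$. Then the ages of $\zeta$ and $\zeta^{-1}$ add up to $3$. One of them has age $1$ and gives a crepant divisor.

Suppose instead that $V$ is singular at $o$, and embed the germ equivariantly as $\{F=0\}\subset\C^4$. Let $\nu,\nu'\in(0,1]^4$ be the weights of types $\zeta,\zeta^{-1}$. At most one coordinate is fixed by $\zeta$.
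\begin{itemize}
\item If none is fixed, then $\sum(\nu_j+\nu'_j)=4$, and $\nu(F)+\nu'(F)$ is a positive integer.
\item If one is fixed, then $\sum(\nu_j+\nu'_j)=5$. A power of that coordinate occurs in $F$, so $\nu(F)$ and $\nu'(F)$ are both positive integers.
\end{itemize}
In either case $\mathcal A(\nu)+\mathcal A(\nu')\leq3$, so one of the two equals $1$. By Lemma \ref{L:weights}, distinct pairs $\{\zeta,\zeta^{-1}\}$ give distinct crepant divisors. Their center on $V/\mu_m$ is a point, so they differ from those found in (b).

Thus classes (b) and (c) together have at most $2r_p$ elements.
\end{proof}

\section{Reducing the inequality to a local estimate}\label{S:red}

We return to the model $\f\colon X\to Z$ of \S\ref{S:prelim}. For $p\in Z$, let $n_p$ be the number of divisors $E_j$ with center $p$ and $M^2E_j>0$.

\subsection{The general local member}\label{SS:member}
Suppose $n_p>0$. Over a small neighborhood of $p$, let $T$ be a general member of the free linear system $|M|$. It is smooth. By Proposition \ref{P:van}(2), $S'=\f(T)$ is normal and has a rational singularity at $p$. So the curves $C_i$ of $T$ over $p$ are smooth and rational, and they form a tree with normal crossings. Put $C_i^2=-k_i$. Since $K_T=M|_T$ is nef, $k_i\geq2$.

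By Bertini's theorem, each $C_i$ lies on exactly one $E_j$. This divisor has center $p$, and $E_j|_T$ is reduced. If $M^2E_j>0$, then $E_j|_T$ is a single curve $C_i$, with $k_i-2=M^2E_j$. If $M^2E_j=0$, then $E_j|_T$ consists of $(-2)$-curves or is empty.

Each branch $b$ at $p$ of a curve $B$ lifts to one branch of $E_{B,1}|_T$, which we also call $b$. Therefore
\[
N|_T=\sum_i\delta_iC_i+\sum_b\Big(1-\frac1{e_b}\Big)b,\qquad 0<\delta_i<1 .
\]
Let $m=m_p$ be the Cartier index of $S$ at $p$. Then $m\delta_i\in\Z$, and each $e_b$ divides $m$. Define
\[
\Lambda_p=\sum_{k_i\geq3}\big(\delta_i(k_i-2)-1\big)-\sum_{b,i}(e_b-1)\,\delta_i\,(b\cdot C_i).
\]
If $n_p=0$, put $\Lambda_p=0$.

\begin{proposition}[Local estimate]\label{P:local}
We have $\Lambda_p\leq2r_p$. Suppose moreover that $r_p>0$, that there are no branches at $p$, and that $2r_p-\Lambda_p<1$. Then $T$ has a single curve $C_1$ over $p$, and
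\[
m\geq3,\quad k_1=2m,\quad\delta_1=1-\frac1m,\quad r_p=m-2,\quad 2r_p-\Lambda_p=1-\frac2m.
\]
\end{proposition}

The proof is given in \S\ref{S:local}.

\subsection{The divisors over curves}

\begin{lemma}\label{L:B}
Let $E=E_{B,1}$ and $e=e_B$. Then $M^2E_{B,i}=0$ for $i\geq2$, and
\[
\Big(1-\frac1e\Big)M^2E\leq2(e-1)-\frac{2(e-1)}e-(e-1)\sum_{\dim\f(E_j)=0}c_j\,MEE_j .
\]
\end{lemma}

\begin{proof}
Let $i\geq2$. On a resolution of $E_{B,i}$, the pull-back of $M$ is effective, vertical and relatively nef. By Zariski's lemma it is numerically a nonnegative multiple of $\gamma_i$. So $M^2E_{B,i}=0$ and $MEE_{B,i}\geq0$. For every other $E_j\neq E$, the cycle $EE_j$ is effective and contracted by $\f$. So $MEE_j\geq0$ for all $E_j\neq E$.

Let $H$ be the pull-back of a sufficiently ample Cartier divisor on $Z$. A general member of $|M+H|$ cuts an integral curve on $E$. By adjunction, $(M+H+E)(M+H)E\geq-2$. Now $H^2E=0$, and $HE$ is numerically a multiple of $\gamma_1$, on which $2M+E$ has degree $0$. Hence $ME^2\geq-2-M^2E$.

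Since $-D$ is nef, we obtain
\[
0\geq DME\geq\frac1eM^2E-2\Big(1-\frac1e\Big)+\sum_{\dim\f(E_j)=0}c_j\,MEE_j .
\]
Multiplying by $e-1$ gives the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{T:vol} and of Theorem \ref{T:main}(1)}
Put $n=\sum n_p$. The curves on $M$ span $N_1(Z/Y)$, because $\psi^{-1}(q)=S$. The $n$ cycles $ME_j$ counted by $n$ lie on $M$ and are contracted by $\f$. They are independent in $N_1(X/Y)$: the matrix $(ME_iE_j)$ can be computed on the surfaces $T$, where it is negative definite. With Proposition \ref{P:noether} this gives
\[
\epsilon:=10-M^3-(f+1)-n\geq10-M^3-\rho_X(M)\geq0 .
\]

Since $ND^2=0$, we have $\vol(S)-M^3=D^3-M^3=NDM+NM^2$. Here $NDM\leq0$, because $-D$ is nef. If $E_j$ has center $p$, then $ME_{B,1}E_j$ is the intersection number on $T$ of $E_j|_T$ with the branches of $B$. So Lemma \ref{L:B} gives
\[
NM^2-n\leq\sum_B\Big(2(e_B-1)-\frac{2(e_B-1)}{e_B}\Big)+\sum_p\Lambda_p .
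\]
Combining these with \eqref{E:r}, we find
\begin{equation}\label{E:main}
2r+7-f-\vol(S)\ \geq\ \epsilon+\sum_B\frac{2(e_B-1)}{e_B}+\sum_p(2r_p-\Lambda_p).
\end{equation}
The right side is nonnegative by Proposition \ref{P:local}. This proves Theorem \ref{T:vol}. Since $\vol(S)>0$ and $f$ is an integer, it follows that $f\leq2r+6$. \qed

\section{Proof of the local estimate}\label{S:local}

If $n_p=0$ there is nothing to prove. We assume $n_p>0$, so that some $k_i\geq3$, and keep the notation of \S\ref{SS:member}.

\subsection{The graph}
Let $\Gamma$ be the dual graph of the curves $C_i$, enlarged as follows. For each $b$ and $i$, attach $b\cdot C_i$ new vertices to $C_i$, and call them \emph{arrows}. An arrow coming from $b$ has \emph{order} $e=e_b$ and coefficient $\delta=1-1/e$. Every branch gives at least one arrow. At each vertex put $a=1-\delta$.

The equation $(K_T+N|_T)\cdot C_i=D\cdot C_i=0$ reads
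\begin{equation}\label{E:vertex}
k_ia_i=2-\sum_{v\text{ adjacent to }C_i}\delta_v .
\end{equation}
At a curve of valence at most $2$ this says $a_{i-1}+a_{i+1}=k_ia_i$, provided a missing neighbor is given the value $a=1$. So $a$ is convex along strings, and the sums $\sum a_i(k_i-2)$ telescope.

In a sum over arrows, $a_i$ will denote the value at the curve carrying the arrow. Put
\begin{gather*}
Q=\sum_{k_i\geq3}\big(\delta_i(k_i-2)-1\big)+\sum_{\text{arrows}}(e-1)a_i,\\
\sigma=\sum_ia_i(k_i-2),\qquad\sigma^+=\sigma+\sum_{\text{arrows}}a_i .
\end{gather*}
Then
\begin{equation}\label{E:LQ}
\Lambda_p\leq Q-\sum_b(e_b-1),
\end{equation}
and Proposition \ref{P:index} gives $2r_p-\Lambda_p\geq m-1-Q$. So Proposition \ref{P:local} holds whenever
\begin{equation}\label{E:goal}
Q\leq m-1,\quad\text{and}\quad Q\leq m-2\ \text{ if there are no arrows.}
\end{equation}
Since $a_i\geq1/m$, we have $\delta_i\leq(m-1)a_i$. As $e\leq m$, this gives
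\begin{equation}\label{E:Q}
Q\leq(m-1)\sigma-1+\sum_{\text{arrows}}(e-1)a_i\leq(m-1)\sigma^+-1 .
\end{equation}

Next we determine the shape of $\Gamma$. By \eqref{E:vertex}, every neighbor of a curve $C_i$ has $\delta\geq\delta_i/2$. Equality holds only for a $(-2)$-curve with no other neighbor. If $C_i$ has valence at least $3$, then \eqref{E:vertex} shows that each neighbor $v$ satisfies
\[
a_v\geq(k_i-1)a_i\geq a_i .
\]
So $a$ is nondecreasing along every string that leaves $C_i$.

Suppose there were a vertex of valence at least $4$, or two vertices of valence $3$. Then equality would hold in these estimates, and $\Gamma$ would contain an affine diagram of type $D$ made of $(-2)$-curves. This contradicts negative definiteness. Hence $\Gamma$ is a chain or a fork with three arms.

\subsection{Forks}
Let $C_0$ be the center. For an arm $\alpha$, let $a_\alpha$ be the value at its last curve, or $a_0$ if the arm is just an arrow. Put $\eta_\alpha=1/e$ if the arm ends in an arrow of order $e$, and $\eta_\alpha=1$ otherwise. Then $a_0\leq a_\alpha\leq\eta_\alpha$. Summing \eqref{E:vertex} gives
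\[
\sigma=\sum_\alpha(\eta_\alpha-a_\alpha)-\delta_0 .
\]

Suppose there are at least two arrows. Two arms with arrows contribute at most $1/2$ each to $\sigma^++\delta_0$. The third contributes $1-a_\alpha$ or $1/e$. Both are at most $\delta_0$, since $a_0\leq a_\alpha$ and $a_0\leq1/2$. So $\sigma^+\leq1$, and \eqref{E:Q} gives \eqref{E:goal}.

Suppose there is at most one arrow. For an arm without an arrow, let $d_\alpha$ be the absolute value of its determinant. Let $d'_\alpha,d''_\alpha\geq1$ be the same quantity with the first, respectively last, curve removed. Solving \eqref{E:vertex}, we find that the first curve has value $(1+d'_\alpha a_0)/d_\alpha$, and that $a_\alpha=(d''_\alpha+a_0)/d_\alpha$. For an arm with an arrow, put $d_\alpha=2$ and $d'_\alpha=0$; its first vertex has value at most $1/2$.

Equation \eqref{E:vertex} at $C_0$ now gives
\[
\sum\frac1{d_\alpha}-1\geq a_0\Big(k_0-\sum\frac{d'_\alpha}{d_\alpha}\Big)>0,
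\]
where the last inequality holds by negative definiteness. Every arm satisfies $\eta_\alpha-a_\alpha\leq1-(1+a_0)/d_\alpha$. Hence
\[
\sigma\leq2+a_0-(1+a_0)\sum\frac1{d_\alpha}<1.
\]
The arrow, if there is one, contributes $(e-1)a_\alpha<1$ to $Q$. So \eqref{E:Q} again gives \eqref{E:goal}.

\subsection{Chains}
If $\Gamma$ is a chain with two arrows, of orders $e$ and $e'$, then $\sigma^+=1/e+1/e'\leq1$, and \eqref{E:goal} holds.

We may therefore assume that $\Gamma$ is a chain $C_1,\dots,C_l$ with at most one arrow, attached to $C_l$. Let $e$ be its order, and put $e=1$ if there is no arrow. Define the \emph{heights}
\[
h_0=m,\qquad h_i=ma_i\quad(1\leq i\leq l),\qquad h_{l+1}=m/e .
\]
They form a convex sequence of positive integers, with $h_{i-1}+h_{i+1}=k_ih_i$ and
\begin{equation}\label{E:tele}
m\sigma=\sum h_i(k_i-2)=(m-h_1)+(h_{l+1}-h_l).
\end{equation}
If $e=1$, we orient the chain so that $h_1\leq h_l$.

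Suppose $h_1\geq2$, and put $\kappa=\sum(k_i-2)$. Then $Q<\kappa-1$ if $e=1$, and $Q<\kappa-1+h_l/h_{l+1}$ in general.

Assume first that $h_1,\dots,h_l\geq2$, so that $2\kappa\leq m\sigma$. If $h_l\leq h_{l+1}$, then \eqref{E:goal} follows from $\kappa\leq m-2$. If $h_l>h_{l+1}$, then $e>1$, and $h_1\geq h_l$ by convexity. So $Q<\kappa-1+h_l\leq m-1$.

Assume next that the curves of height $1$ are $C_i,\dots,C_j$, where $i\geq2$. They contribute $h_{i-1}+h_{j+1}-2$ to $\kappa$. Hence
\[
2\kappa\leq(m-h_1)+(h_{l+1}-h_l)+h_{i-1}+h_{j+1}-2 .
\]
By convexity $h_{i-1}\leq h_1$ and $h_l\leq h_{l+1}$. If $e=1$, then $j<l$ and $h_{j+1}\leq h_l$. If $e>1$, then $h_{j+1}\leq h_{l+1}\leq m/2$. In both cases $\kappa\leq m-1$, and \eqref{E:goal} follows.

\subsection{Chains with $h_1=1$}
In this last case \eqref{E:goal} can fail, and we need more crepant divisors than Proposition \ref{P:index} provides. By \eqref{E:tele}, $\sigma^+\leq2-2/m$. So
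\begin{equation}\label{E:Q2}
Q\leq2m-5+\frac2m\leq2m-4 .
\end{equation}

Define vectors in $\Z^2$ by $v_0=(-1,m)$, $v_1=(0,1)$ and $v_{i+1}=k_iv_i-v_{i-1}$. The second coordinate of $v_i$ is $h_i$. The vectors $v_1,\dots,v_l$ give the minimal resolution of the cone spanned by $v_0$ and $v_{l+1}$. Write
\[
e\,v_{l+1}=(s-1,m),\qquad s\geq2,\qquad e=\gcd(s-1,m).
\]

\begin{lemma}\label{L:toric}
If $m\geq4$ and $s\equiv\pm1\pmod m$, then \eqref{E:goal} holds. In all other cases
\begin{equation}\label{E:more}
2r_p\geq2m-4-(e-1).
\end{equation}
\end{lemma}

\begin{proof}
For $m\leq3$, \eqref{E:more} follows from Proposition \ref{P:index}. Let $m\geq4$.

If $s\equiv1$, then $e=m$ and the heights are $m,1,\dots,1$. So $(k_i)=(m+1,2,\dots,2)$, and $Q=m-2$.

If $s=cm-1$, then $e\leq2$. The vectors $v_1,\dots,v_l$ are $(0,1),\dots,(c-1,1)$, followed by $(jc-1,j)$ for $2\leq j<m/2$. So $k_1\leq m+2$, and all other $k_i\leq3$. The first sum in $Q$ is then at most $m-2$, and the arrow, if any, contributes less than $1$.

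Now let $s\not\equiv\pm1$. The surface $S'$ has a cyclic quotient singularity, and the branch $b$, if present, meets the chain transversally at $C_l$. So the pair $(S',(1-1/e)b)$ is toric \cite[\S3.3]{Ko}. It is given by the cone above, and its log discrepancy is the second coordinate divided by $m$. This pair is klt, so $(Z,S')$ is plt at $p$ by inversion of adjunction \cite[Theorem 4.9]{Ko}.

Let $\tilde Z$ be the cyclic cover defined by $S'$. The preimage of $S'$ is a normal Cartier divisor $\{t=0\}$. It is a Gorenstein crepant cover of the toric pair, of degree $m$, and so it corresponds to the sublattice $\Z\times m\Z$. Thus it is the surface $uv=w^s$, and $\mu_m$ acts on $u,v,w$ with weights $1,s-1,1$. By the equivariant Morse lemma with parameters,
\[
\tilde Z=\{uv=h(w,t)\}\subset\C^4 .
\]
The residue $du\,dw\,dt/u$ is invariant, so $t$ has weight $-1$.

For $0<i<m$, let $\phi_i$ be the order of $h$ when $w,t$ have weights $i/m$, $1-i/m$. Consider the weights $(\nu_1,\nu_2,i/m,1-i/m)$ with $\nu_1+\nu_2=\phi_i$. All of them satisfy the conditions of Lemma \ref{L:weights}(2). Let $\langle\cdot\rangle$ denote the representative modulo $\Z$ in $(0,1]$. The number of these weights is
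\[
\phi_i+1-\frac im-\Big\langle\frac{(s-1)i}m\Big\rangle .
\]
Summing over $i$ gives $2r_p\geq2\sum\phi_i-(e-1)$.

Every monomial $w^\alpha t^\beta$ of $h$ has $\alpha-\beta\equiv s\pmod m$. If $m$ divides $s$, then each $\phi_i\geq1$, and we are done. Otherwise let $s_0\in[2,m-2]$ be the residue of $s$. Then
\[
m\phi_i\geq\min\{s_0i,\ (m-s_0)(m-i)\},
\]
and hence $2\sum\phi_i\geq s_0(m-s_0)\geq2m-4$.
\end{proof}

Suppose that \eqref{E:more} holds. Together with \eqref{E:LQ} and \eqref{E:Q2}, it gives $\Lambda_p\leq2r_p$. For the last assertion of Proposition \ref{P:local}, let $e=1$, so that $\Lambda_p=Q$. There are three possibilities.
\begin{itemize}
\item If $h_l\geq2$, then $m\geq3$ and $\sigma\leq2-3/m$. So $Q\leq2m-5$.
\item If $h_l=1$ and $l\geq2$, then $k_1=k_l=m+1$. So $Q=2m-6+2/m\leq2m-5$.
\item If $l=1$, then $k_1=2m$ and $Q=2m-5+2/m$.
\end{itemize}
Hence $2r_p-\Lambda_p<1$ forces $l=1$ and $r_p=m-2$. Since $r_p>0$, we have $m\geq3$. This completes the proof of Proposition \ref{P:local}. \qed

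\section{The analytic structure in the case of equality}\label{S:eq}

We now prove Theorem \ref{T:main}(2). Suppose $f=2r+6$. The left side of \eqref{E:main} is then $1-\vol(S)<1$. So $\epsilon=0$, and $M$ is a smooth rational surface by Proposition \ref{P:noether}. There are no curves $B$. Each point $p$ with $r_p>0$ is of the special type described in Proposition \ref{P:local}, and there are $n$ such points. Moreover
\begin{equation}\label{E:eq}
\vol(S)\leq1-\sum_p\Big(1-\frac2{m_p}\Big),\quad r-1=\sum_p(m_p-2),\quad K_M^2=3-2r-n .
\end{equation}

We shall compute the ring $R=\bigoplus_k I_k/I_{k+1}$. By Kawamata--Viehweg vanishing,
\[
R_k=H^0\big(\OO_Z(-kS)/\OO_Z(-(k+1)S)\big).
\]
If $r=1$, then $M=S$ is a weak del Pezzo surface of degree $1$, and $R$ is its anticanonical ring. This ring has generators $z,w,y,x$ of degrees $1,1,2,3$ and one sextic relation, which contains $x^2$ and $y^3$. In the next two subsections we assume $r\geq2$.

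\subsection{A conic bundle on $M$}
Over each $p$, exactly one $E_j$ meets the general member $T$. The bundle $\OO_X(M)$ is trivial on the others, so they miss $M$. Let $C_p$ be the restriction of this one divisor to $M$. Then $C_p^2=-2m_p$ and $K_MC_p=2m_p-2$. Put
\[
P=-K_M-\sum C_p,\qquad L=-D|_M=P+\sum\frac1{m_p}C_p .
\]
The divisor $L$ is nef, with $LC_p=0$ and $LP=L^2=\vol(S)$. Riemann--Roch and \eqref{E:eq} give
\[
\chi(P)=1+K_M^2+\sum(2m_p-3)=2.
\]
Since $L(K_M-P)<0$, we have $h^2(P)=0$. So $P$ moves.

Let $F$ be a moving component of a general member of $|P|$. It is nef. The system $|K_M+F|$ is empty, so $F$ is a smooth rational curve and $-K_MF=F^2+2$. With $m=\max m_p$ we get
\[
\frac2m\leq\frac{-K_MF}m=\frac{PF+\sum C_pF}m\leq LF\leq LP=\vol(S).
\]
Compare this with \eqref{E:eq}, recalling that each $m_p\geq3$. We see that there is only one point $p$, that $m=r+1$, and that equality holds throughout.

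Write $C=C_p$. Then $F^2=PF=0$, $CF=2$ and $L(P-F)=0$. We also compute $P^2=0$. By the Hodge index theorem, $P\sim F$.

\subsection{The graded ring}
The sheaves $\OO_Z(-kS)$ are Cohen--Macaulay \cite[5.25]{KM}, so their successive quotients have depth $2$ at $p$. Hence $R_k=H^0(M\setminus C,-kK_M)$. On the other hand, a function in $I_k$ vanishes to order at least $k(1-1/m)$ along the divisor that cuts out $C$. Therefore
\[
R_k=H^0\big(M,-kK_M-\lceil k(1-1/m)\rceil C\big)=H^0\big(M,kF+\lfloor k/m\rfloor C\big).
\]

By Proposition \ref{P:van}(2), $H^1(\OO_C)=0$. Also $\chi(\OO_C)=1$. So the numerically trivial bundle $\OO_C(mF+C)$ is trivial. Moreover, the direct image of $\OO_C$ under the pencil $|F|$ has rank $2$ and only constant sections, with no higher cohomology. It is therefore $\OO\oplus\OO(-1)$.

For $1\leq j\leq k/m$ we have exact sequences
\[
0\to\OO_M(kF+(j-1)C)\to\OO_M(kF+jC)\to\OO_C((k-jm)F)\to0 .
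\]
By induction on $j$, all their terms have $H^1=0$.

Let $z,w$ be a basis of $R_1$. Choose $y\in R_m$ not vanishing on $C$. Choose $x\in R_{m+1}$ so that $zy,wy,x$ restrict to a basis of $H^0(\OO_C(F))$. The sequences show that the elements $y^j$ and $xy^j$, for $j\geq0$, form a basis of $R$ over $\C[z,w]$. So $R$ is generated by $z,w,y,x$, with a single relation. This relation has degree $2m+2$ and contains $x^2$.

\subsection{The equation of $Y$}
Now let $r\geq1$ and $m=r+1$. The ideals $I_k$ define the adic topology of $\OO_{Y,q}$. So lifts of the four generators embed $Y$ as a hypersurface in $\C^4$, and the initial form of its equation is the relation in $R$. After Weierstrass preparation the equation is $x^2=g(y,z,w)$, where $g$ has order at least $2m+2$ for the weights $(m,1,1)$.

We claim that $y^3$ occurs in $g$. For $r=1$ we have seen this. Let $r\geq2$, and suppose it does not. Then $g$ has multiplicity at least $4$. By convexity, $g$ has order at least $2i+2$ for the weights $(i,1,1)$, for every $1\leq i\leq m$.

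The weighted blow-up $\operatorname{Proj}\bigoplus I_k$ is a crepant model of $Y$. Its chart $y\neq0$ is the quotient of
\[
x^2=t^{-2m-2}g(t^m,tz,tw)
\]
by $\mu_m$, acting on $x,z,w,t$ with weights $-1,-1,-1,1$. For $0<i<m$, the weight $(1-\frac im,1-\frac im,1-\frac im,\frac im)$ has $\mathcal A=1$. By Lemma \ref{L:weights} we obtain $m-1=r$ crepant divisors over $q$ other than $S$. This is a contradiction.

Finally, apply Weierstrass preparation to $g$ in the variable $y$, and absorb the unit into $x$. This gives $x^2=y^3+Ay^2+By+C$, where $A,B,C$ have orders at least $2$, $m+2$, $2m+2$. \qed

\section{Examples with $f=2r+6$}\label{S:ex}

We prove Theorem \ref{T:main}(3). Fix $r\geq1$, and let $Y$ be defined by
\[
F=x^2-y^3-Ay^2-By-C,
\]
where $A,B,C$ are general forms in $z,w$ of degrees $2$, $r+3$, $2r+4$. The singularity is isolated, and $F$ is nondegenerate for its Newton polyhedron. So $Y$ has a toric embedded resolution. Its exceptional divisors correspond to the nonmonomial factors of the forms $F_\nu$, for certain primitive positive weights $\nu$, and they have discrepancy $\mathcal A(\nu)-1$.

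Let $\nu=(a,b,c,d)$ be the weights of $x,y,z,w$. The monomials $x^2$, $z^2y^2$ and $w^2y^2$ show that $\nu(F)\leq a+b+\min(c,d)$. Hence $\mathcal A(\nu)\geq\max(c,d)\geq1$, and $Y$ is canonical. The equality $\mathcal A(\nu)=1$ means that $c=d=1$ and $\nu(F)=2a=2b+2$. This happens exactly for
\[
\nu=(b+1,b,1,1),\qquad 2\leq b\leq r+1 .
\]
For each of these weights $F_\nu$ is irreducible. So $Y$ has exactly $r$ crepant divisors.

Let $Z\to Y$ be the weighted blow-up with $b=r+1$, and let $S$ be its exceptional surface. For $r=1$, $S$ is a del Pezzo surface of degree $1$, and $b_2(S)=9$. For $r\geq2$ it is
\[
S=\{x^2=Ay^2+By+C\}\subset\PP(1,1,r+1,r+2).
\]
This is one of the del Pezzo surfaces with a single singular point of type $\frac1{2r+2}(1,1)$ studied in \cite{CP}.

Away from that point, $(z:w)$ maps $S$ to $\PP^1$, with affine conics as fibers. The general fiber is $\C^*$. There are $2r+6$ pairs of lines, over the roots of $B^2-4AC$, and two parabolas, over the roots of $A$. So the Euler characteristic of $S$ is $2r+9$, and $b_2(S)\geq2r+7$.

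Both $Z$ and $Y$ have rational singularities. The exponential sequence therefore identifies the Picard group of the germ $(Z,S)$ with $H^2(S,\Z)$. Hence
\[
f=\rank\Cl(\OO_{Y,q})\geq b_2(S)-1\geq2r+6 .
\]
By Theorem \ref{T:main}(1), equality holds. \qed

\end{document}
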